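# Euclidean TSP and Steiner tree to within 1+ε, in one streaming pass or with polylogarithmically many verifications

Claude

*Autonomous unpublished manuscript*

## Abstract

In every fixed dimension and for every fixed ε > 0, we estimate the lengths of the shortest traveling salesman tour and of the shortest Steiner tree within a factor 1+ε, in one pass over a dynamic stream of points and in polylogarithmic space. The best previous ratios were 2+ε for the tour and the Steiner ratio plus ε for the tree. This answers open questions of Sohler and of Czumaj, Jiang, Krauthgamer and Veselý. The same method gives (1+ε)-accurate strong correction schemes for both problems, with polylogarithmically many verifications, in the model of Gouleakis, Tzamos and Zampetakis.

## 1. Introduction

Gouleakis, Tzamos and Zampetakis [GTZ18] study computation on $n$ known records, of which an unknown subset is valid. A *strong correction scheme* verifies records one at a time and estimates a function of the valid ones. It pays only for verifications of valid records. Their main examples are the traveling salesman problem (TSP) and Steiner tree. They *certify* both within 1+ε. They *strongly correct* them only within a constant factor, in Euclidean space, by estimating the minimum spanning tree (MST).

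The same barrier is well known in *dynamic geometric streams* [Ind04]. Here points of $[\Delta]^d$ are inserted and deleted, with multiplicities at most $\mathrm{poly}(\Delta)$. Frahling, Indyk and Sohler [FIS08] estimate the MST within 1+ε in space $(\varepsilon^{-1}\log\Delta)^{O(d)}$. This gives ratio 2+ε for TSP, and for Steiner tree it gives the Steiner ratio (at least $2/\sqrt3$) plus ε. To my knowledge these ratios have not been improved.

Sohler [Soh12] asked whether any ratio below 2 is possible for planar TSP in polylogarithmic space. Czumaj, Jiang, Krauthgamer and Veselý [CJKV22] extended the Steiner ratio guarantee to Steiner forest. They call ratio 1+ε for TSP and Steiner tree "a major outstanding question". Recent progress on general metrics [MT26] concerns a different model, with polynomially many distance queries.

Fix $d\ge2$ and let $\Delta\ge4$. The notation $O_\varepsilon$ hides factors depending only on ε and $d$.

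**Theorem 1.** For every ε > 0 there are one-pass dynamic streaming algorithms that, with probability at least 2/3, estimate within a factor 1±ε

- (a) the length of the shortest tour, using $(\log\Delta)^{\mathrm{poly}(1/\varepsilon)}$ bits;
- (b) the length of the shortest Steiner tree, using $O_\varepsilon((\log\Delta)^{O(d)})$ bits.

Both algorithms are linear sketches.

**Theorem 2.** For $n$ records in $\mathbb R^d$, both lengths have strong correction schemes with accuracy 1±ε, success probability 2/3 and verification cost $O_\varepsilon(\log^8 n)$.

**Corollary 3.** The cost of Euclidean Steiner forest with $k$ color classes can be estimated within 1±ε in one pass, using $O_\varepsilon(k^2(\log k\Delta)^{O(d)})$ bits.

The constants are very large, and decoding time is not optimized. I do not know whether the exponent in Theorem 1(a) can be made independent of ε.

### Idea of the proof

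The MST length is approximately a sum of local quantities, so it can be sampled. For a tour, the cost of a fine detail along a curve depends on whether the tour runs along that curve once or twice. That choice is global, and it depends in turn on the fine details. The dynamic program of Arora [Aro98] resolves this through $\log\Delta$ nested levels, which is too many for nested sampling.

We cut the quadtree into regions in which the points follow a nearly straight curve. Weighted by length, these regions are nested only $O_\varepsilon(1)$ deep on average (Section 4). Within a region, we squeeze a near-optimal solution through a sequence of single points on the curve. Only a parity passes from one piece to the next, so the dynamic program for the region reduces to a bounded optimization over *sums* (Section 5). We then sample those sums (Section 6).

The regions are modeled on the corona decompositions of David and Semmes [DS91]. We also use Arora's random shift and patching, Baker's shifting [Bak94], and the idea of cutting off dense parts from [BGK12].

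### Results used without proof

**(J)** [Jon90, Oki92]. For a dyadic cube $Q$ of side $\ell(Q)$, let $\beta(Q)$ be the least $\beta$ such that $X\cap 3Q$ lies within distance $\beta\ell(Q)$ of a line. If $X$ lies in a connected set of length $L$, then $\sum_Q\beta(Q)^2\ell(Q)\le C_dL$.

**(BD)** [BD97]. Let $\|e\|$ be the length of a shortest Steiner tree of a finite set $e$. For every integer $h\ge1$ there is a connected hypergraph on $X$, with hyperedges of size at most $2^h$, such that $\sum_e\|e\|\le(1+1/h)\|X\|$.

**(MST)** The MST length can be estimated within a constant factor, with probability 0.99, by a linear sketch of $(\log\Delta)^{O(d)}$ bits [FIS08]. For $\Delta=n^{O(1)}$ it can also be so estimated by a strong correction scheme of cost $\tilde O(\log^4n)$ [GTZ17, GTZ18].

## 2. Preliminaries

We treat both problems together. Let $X\subseteq[\Delta]^d$ be the point set and OPT the optimum. Assume $|X|\ge2$, since (MST) detects the other case.

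The letters $C,c$ denote positive constants that depend only on $d$ and may change between occurrences. We assume that $1/\varepsilon$ is a sufficiently large power of two and prove accuracy $1\pm C\varepsilon$. Parameters are rounded to powers of two, and ties are broken lexicographically.

An event is *likely* if it fails with probability at most 1/100. We use ten likely events and assume each once it has been established.

### Cells

By (MST), it is likely that we know a power of two $\ell_0$ with $100d\,\mathrm{OPT}\le\ell_0\le C\,\mathrm{OPT}$. Shift the dyadic grid by a uniform vector in $\{0,\dots,\ell_0-1\}^d$. A *cell* is a half-open cube of this grid with side in $\{1,2,4,\dots,\ell_0\}$. Let $H=O(\log\Delta)$ be the number of levels. A cell is *nonempty* if it meets $X$, and its *corner* is its least lattice point. It is likely that one cell $Q_0$ of side $\ell_0$ contains $X$.

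Let $m(Q)$ be the sum of the sides of all nonempty cells contained in $Q$. Cutting a tour into arcs shorter than $\ell$ shows that at most $C(1+\mathrm{OPT}/\ell)$ cells of side $\ell$ are nonempty. Hence

$$|X|\le C\,\mathrm{OPT},\qquad m(Q_0)\le CH\,\mathrm{OPT},\qquad \sum_Qm(Q)\le CH^2\,\mathrm{OPT}.\tag{1}$$

### Networks

A *network* $G$ is a finite multigraph whose vertices are points of $\mathbb R^d$. Loops are allowed. Its total edge length is $\|G\|$. The sum $G+G'$ takes the union of the vertices and the disjoint union of the edges.

For TSP, let $\partial G$ be the set of odd-degree vertices. For Steiner tree, let $\partial G=\emptyset$, and ignore all statements about parity. In both cases OPT is the least length of a connected network $G$ that contains $X$ and has $\partial G=\emptyset$.

Write $G\succeq F$ if

1. every vertex of $F$ is a vertex of $G$, and vertices connected in $F$ are connected in $G$;
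2. every component of $G$ contains a vertex of $F$;
3. $\partial G=\partial F$.

This relation is reflexive, transitive and preserved by sums.

By doubling suitable edges of a tree, we can make any even-sized set of its vertices the odd set. Applying this to a spanning tree gives the following fact.

**Repair.** Suppose $F$ is nonempty, and $F$ and $G$ together have at most $q$ vertices, all in a set of diameter $\lambda$. Then $N+G\succeq F$ for some $N$ with $\|N\|\le2q\lambda$.

## 3. A solution with few ports

Put $k=2$ for TSP and $k=2^{1/\varepsilon}$ for Steiner tree. A *solution* $\mathcal E$ is a connected multi-hypergraph on $X$ with hyperedges of sizes 2 to $k$. For TSP all its degrees must be even. Its cost is $\|\mathcal E\|=\sum_e\|e\|\ge\mathrm{OPT}$.

Fix $x_0\in X$. A *port* of a cell $Q$ is a point of $X\cap Q$ that equals $x_0$ or belongs to a hyperedge not contained in $Q$. We need a version of Arora's structure theorem in which the ports are input points.

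**Lemma 4.** Let $r=(Ck/\varepsilon)^{Ck}$. It is likely that some solution of cost at most $(1+C\varepsilon)\mathrm{OPT}$ has at most $r$ ports in every cell.

*Proof.* Start with an optimal tour or with the hypergraph from (BD), chosen independently of the shift. Let $c_e$ be the initial cost of $e$.

Process the sides $\ell=1,2,\dots,\ell_0$ in order. A hyperedge is *crossing* if it meets at least two cells of side $\ell$. We will add edges only inside such cells, and move points of hyperedges only within such cells. So every crossing hyperedge comes from an initial one and meets the same cells as it did initially. Call it *long* if $c_e\ge k\ell/\varepsilon$, and *short* otherwise.

*Long hyperedges.* In each cell met by long hyperedges, choose one of their points $p$. In each long hyperedge, replace each other point $x$ of this cell by $p$, and add the edge $xp$. Connectivity and parities are preserved. Over all levels, the cost incurred for $e$ is at most $\sum_{\ell\le\varepsilon c_e/k}Ck\ell\le C\varepsilon c_e$.

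*Short hyperedges.* Group them by the set of cells they meet. In each group with $q\ge q_0=(Ck^2/\varepsilon)^d$ members, delete an even number of members so that one or two remain. In each cell of the group, add a spanning tree on the group's points, doubling edges to restore the parities. The result is still a solution.

Any $kq$ points in a cell have a spanning tree of length at most $C\ell(kq)^{1-1/d}$. So the added cost is at most $Ck^2\ell q^{1-1/d}\le\varepsilon\ell(q-2)$. Charge $\varepsilon\ell$ to each deleted hyperedge.

A cell meets at most $(Ck/\varepsilon)^{dk}$ groups, so it now has at most $r$ ports. Later levels create new incidences only at points of hyperedges that are still crossing. Those points are already ports of all smaller cells containing them. Thus a processed cell never gains a port.

It remains to bound the charges. Let $Y_i(e)$ be $2^i$ times the number of hyperplanes of the side-$2^i$ grid that separate points of the initial hyperedge $e$. Reveal the bits of the shift from low to high. Each hyperplane survives to the next level with probability 1/2, so $Y_i(e)$ is a nonnegative martingale with $Y_0(e)\le dc_e$.

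The level at which $e$ is deleted is a stopping time, and deletion at side $2^i$ implies $Y_i(e)\ge2^i$. By optional stopping, the expected charge to $e$ is at most $\varepsilon dc_e$. Apply Markov's inequality to $\|\mathcal E\|-\mathrm{OPT}\ge0$. ∎

Fix this solution $\mathcal E$. It is used only in the analysis.

The *components of $Q$* are those of the hypergraph on $X\cap Q$ formed by the hyperedges contained in $Q$. Each component contains a port, and every odd vertex is a port. Let $\bar F_Q$ be a forest on the ports, with some edges doubled, that has the same connectivity among ports and the same odd vertices. In particular, $\bar F_{Q_0}$ is the single vertex $x_0$.

## 4. Decomposition into nearly straight regions

### 4.1 Heavy cells

Heavy cells will control the variance of our estimator. Give the cells pairwise independent values $h(R)$, uniform in $\{0,1/\ell_0,\dots,1-1/\ell_0\}$. Let $Z(Q)$ count the nonempty cells $R\subseteq Q$ with $h(R)<\ell(R)/\ell(Q)$. Put $\mu=rH^2/\varepsilon$.

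A nonempty cell $Q$ is *heavy* if $Z(Q)>\mu$ or $Q=Q_0$, and *light* otherwise. The *status* of a cell is empty, light or heavy.

We have $\operatorname{Var}Z(Q)\le\mathbb EZ(Q)=m(Q)/\ell(Q)$. Markov's inequality gives $\Pr[Z(Q)>\mu]\le m(Q)/(\mu\ell(Q))$. If $\mathbb EZ(Q)>2\mu$, Chebyshev's inequality gives $\Pr[Q\text{ light}]\le4/\mathbb EZ(Q)$. So in all cases $\Pr[Q\text{ light}]\cdot m(Q)/\ell(Q)\le2\mu$. By (1), each of the following is likely:

$$\sum_{Q\ne Q_0\text{ heavy}}\ell(Q)\le\frac{C\varepsilon}{r}\mathrm{OPT},\qquad \sum_{Q\text{ light}}\frac{m(Q)^2}{\ell(Q)}\le C\mu H^2\,\mathrm{OPT}.\tag{2}$$

### 4.2 Tops

Put $K=1/\varepsilon$, $\eta=24/K$ and $\kappa=c/(rK^2)$, with $c$ sufficiently small. We define a tree of nonempty cells called *tops*. It starts at $Q_0$, and a top of side 1 has no successors. Let $Q$ be a top of side at least 2.

Take the corners of the nonempty cells in $Q$ of side $\max(1,\kappa\ell(Q))$. Let $\theta$ be parallel to a farthest pair of them, or to the first axis if there is only one. Scale it so that $\theta_j=|\theta|_\infty=1$ for some $j$. Define the linear maps

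$$t(x)=x_j,\qquad w(x)=x-t(x)\theta .$$

The *intervals of $Q$* are the dyadic intervals $t(S)$ for cells $S\subseteq Q$. We say that $S$ lies *over* $t(S)$. An interval $I$ is *crooked* if there are two nonempty cells in $Q$ of side $|I|$, over intervals within distance $K|I|$ of $I$, whose corners $a,a'$ satisfy $|w(a-a')|_\infty>10|I|$. Replacing the corners by other points of the two cells changes this quantity by at most $2|I|$.

Start at $t(Q)$ and bisect recursively. Stop at $I$, and call it a *leaf*, if any of the following holds:

- $|I|=1$;
- all cells over $I$ are empty;
- $I$ is crooked;
- some cell over $I$ other than $Q$ is heavy.

Intervals that are bisected are called *internal*. The interval $t(Q)$ is always internal. The *successors* of $Q$ are the nonempty cells over its leaves. They are tops, and they partition $X\cap Q$. By the last stopping rule, every heavy cell is a top.

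**Lemma 5.** Let $J$ be internal, and let $x,y\in X\cap Q$ with $t(x)\in J$. Then
$$|w(y-x)|_\infty\le12|J|+\eta\operatorname{dist}(t(y),J).$$

*Proof.* Let $J'$ be the smallest interval of $Q$ that contains $J$ and satisfies $\operatorname{dist}(t(y),J')\le K|J'|$. It is not crooked, so $|w(y-x)|_\infty\le12|J'|$. If $J'\ne J$, minimality gives $\operatorname{dist}(t(y),J)>K|J'|/2$. ∎

Applied to the parent of a leaf, the lemma shows that at most $C$ successors lie over each leaf. Hence the successors of $Q$ have total side at most $C\ell(Q)$.

Next we fit a curve to $X\cap Q$. Put $\gamma_j=0$. For $i\ne j$ and $u\in\mathbb R$, put

$$\gamma_i(u)=\min_{y\in X\cap Q}\big(w_i(y)+2\eta|u-t(y)|\big),\qquad z(u)=u\theta+\gamma(u).$$

Each $\gamma_i$ is $2\eta$-Lipschitz, $z$ is $C$-Lipschitz, and $t(z(u))=u$.

**Lemma 6.** Let $u$ lie in the closure of an internal interval $J$. Every minimizer $y$ in the definition of $\gamma_i(u)$ has $|t(y)-u|\le K|J|$. Moreover, all $y\in X\cap Q$ satisfy
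$$|y-z(t(y))|_\infty\le24|J|+3\eta|t(y)-u|.\tag{3}$$

*Proof.* Choose $x\in X\cap Q$ with $t(x)\in J$. Its term in the minimum is at most $w_i(x)+2\eta|J|$. By Lemma 5, the term of any $y$ is at least $w_i(x)-12|J|+\eta|u-t(y)|$. This proves the first claim and gives $|\gamma(u)-w(x)|_\infty\le12|J|$. For (3), write
$$y-z(t(y))=w(y-x)+\big(w(x)-\gamma(u)\big)+\big(\gamma(u)-\gamma(t(y))\big).\qquad∎$$

### 4.3 The tops have small total size

Unlike the bound on $m(Q_0)$ in (1), the next bound has no factor $H$.

**Lemma 7.** $\sum_{Q\text{ top}}\ell(Q)\le\Pi\cdot\mathrm{OPT}$, where $\Pi=CrK^{d+3}\kappa^{-2}$.

*Proof.* Call a cell $S$ *flat* if the points of $X$ within $\ell_\infty$-distance $2K\ell(S)$ of $S$ lie within $\kappa\ell(S)$ of a line. If $S$ is not flat, the dyadic cube of side $2K\ell(S)$ containing it has $\beta\ge\kappa/(2K)$. (Here the grid is extended to all scales.) By (J), the non-flat cells have total side at most $CK^{d+1}\kappa^{-2}\mathrm{OPT}$.

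Call a top *regular* if it is flat, has side greater than 1, and lies over a crooked leaf of its predecessor. Any other top is $Q_0$, is a unit cell, is not flat, or lies over the same leaf as a heavy cell. By (1) and (2), the total side $\Xi$ of the irregular tops satisfies
$$\Xi\le CK^{d+1}\kappa^{-2}\mathrm{OPT}.$$

Let $\Phi(Q)\le Cr\ell(Q)$ be the sum of the diameters of the components of $Q$. Let $L_*$ and $\Phi_*$ be the sums of $\ell(Q)$ and $\Phi(Q)$ over the regular tops.

*Step 1: a regular top $Q$ satisfies*
$$|w(x-y)|\le C\kappa\ell(Q)\quad\text{for all }x,y\in X\cap Q.\tag{4}$$
The corners used to choose $\theta$ lie within $\delta=C\kappa\ell(Q)$ of a line. If their diameter is $\lambda>0$, the angle between $\theta$ and this line has sine at most $2\delta/\lambda$. So every difference of corners lies within $4\delta$ of $\mathbb R\theta=\ker w$. This is also true if $\lambda=0$. Every point of $X\cap Q$ is within $C\kappa\ell(Q)$ of one of the corners, and (4) follows.

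*Step 2: bounding $L_*$ by $\Phi_*$.* Let $Q$ be regular. By (4), its crooked leaves have length at most $C\kappa\ell(Q)$. The projections of its components under $t$ span at most $r$ intervals, of total length at most $\Phi(Q)$. Every leaf with a successor over it meets these intervals, and all but $2r$ such leaves lie inside them. So the regular successors of $Q$ have total side at most $C\Phi(Q)+Cr\kappa\ell(Q)$. The successors of irregular tops contribute at most $C\Xi$. Therefore
$$L_*\le C(\Phi_*+r\kappa L_*+\Xi).\tag{5}$$

*Step 3: regular successors are tilted.* Let $S$ be a regular successor of $Q$. Its leaf is crooked, which gives $x,y\in X\cap Q$ with $|w(x-y)|_\infty>8\ell(S)$. By Lemma 5, applied to the parent of that leaf, both points lie within $\ell_\infty$-distance $2K\ell(S)$ of $S$.

Let $v$ be the unit direction of a line witnessing that $S$ is flat. Then $x-y$ is within $2\kappa\ell(S)$ of $\alpha v$ for some $|\alpha|\le CK\ell(S)$. Hence $|w(v)|\ge c/K$, so the angle between this line and $\theta$ has sine at least $c/K$. Each component $Y$ of $S$ therefore has width at most
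$$(1-c/K^2)\operatorname{diam}Y+2\kappa\ell(S)$$
in direction $\theta$.

*Step 4: telescoping.* A hyperedge is *native* to $Q$ if $Q$ is the smallest top containing it. Let $\nu(Q)$ be the total cost of these hyperedges, so that $\sum_Q\nu(Q)=\|\mathcal E\|$.

Let $Q$ be regular. By (4), the diameter of a component of $Q$ exceeds its width in direction $\theta$ by at most $C\kappa\ell(Q)$. By connectedness, this width is at most the sum of the widths of the successor components and native hyperedges that form it. So
$$\Phi(Q)\le\nu(Q)+Cr\kappa\ell(Q)+(1-c/K^2)\sum_{S\text{ regular}}\Phi(S)+Cr\sum_{S\text{ irregular}}\ell(S),$$
where $S$ ranges over the successors of $Q$. Summing over all regular $Q$ gives
$$\Phi_*\le CK^2(\|\mathcal E\|+r\kappa L_*+r\Xi).$$
Substitute this in (5). By the choice of $\kappa$, the coefficient of $L_*$ on the right is at most 1/2. Thus $L_*\le CK^2(\|\mathcal E\|+r\Xi)$, and the lemma follows. ∎

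## 5. A recursion of constant depth

Put
$$D=r\Pi/\varepsilon,\qquad M=rK\Pi/\varepsilon,\qquad A=r^2\Pi/\varepsilon .$$
These do not depend on $\Delta$. For TSP they are polynomial in $1/\varepsilon$.

### 5.1 Roots, windows and blocks

**Roots.** A heavy top has generation 0. Any other top has generation one more than its predecessor. Choose a residue modulo $D$ uniformly at random. A top is a *root* if it is heavy or its generation has this residue. A chain of consecutive non-root tops has fewer than $D$ members. By (2) and Lemma 7, it is likely that
$$\sum_{R\ne Q_0\text{ root}}\ell(R)\le C\varepsilon\,\mathrm{OPT}/r.\tag{6}$$

**Windows.** Mark integer positions pairwise independently, each with probability $1/M$. Fix a top $Q$ with $\ell=\ell(Q)\ge2$. A *boundary* $u$ is a common endpoint of two consecutive leaves, and $s(u)$ is the length of the shorter of the two.

Cut $t(Q)$ at every marked boundary, and at every boundary where the two lengths differ by a factor greater than $M$. If a resulting piece has more than $2M^2$ leaves, cut it at all its boundaries. The cuts are *necks* and the final pieces are *windows*. We write $S\in W$ when the successor $S$ lies over a leaf of the window $W$.

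The necks caused by unequal lengths have $\sum s(u)\le2\ell/M$. Any other boundary is a neck only if it is marked or has $M^2$ consecutive unmarked boundaries immediately on one side. By Chebyshev's inequality this has probability at most $3/M$. The sum of $s(u)$ over all boundaries is at most $\ell$. So $\sigma(Q)=\sum_{u\text{ neck}}s(u)$ has expectation at most $5\ell/M$, and it is likely that
$$\sum_Q\sigma(Q)\le C\varepsilon\,\mathrm{OPT}/(rK).\tag{7}$$

**Blocks.** A window is *large* if its length is at least $\ell/A^2$, and *small* otherwise. Remove the large windows from $t(Q)$. Cut the remaining intervals at the points that divide $t(Q)$ into $A$ equal parts. The results are the *nominal blocks*.

Now move each cut that falls inside a window to the right end of that window. The results are the *blocks*. A small window belongs to the block whose nominal block contains its left end. There are at most $CA^2$ blocks, each of length at most $2\ell/A$. A block can degenerate to a point, which is then the right end of the preceding block.

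### 5.2 The recursion

A *skeleton for $S$* is a nonempty network with at most $r$ vertices, all in the closure of $S$, and edge multiplicities at most 2. For an interval $I$ with ends $u,u'$ and for $\tau\in\{1,2\}$, let $E_\tau(I)$ consist of $\tau$ parallel edges between $z(u)$ and $z(u')$. We call these two points the *terminals* of $I$.

We define $V_Q(F)$ for every top $Q$ and every skeleton $F$ for $Q$. If $Q$ is a unit cell, $V_Q(F)$ is the infimum length of a network $N\succeq F$ that has the point of $X\cap Q$ as a vertex.

Otherwise, let $b=2\sqrt d\,(r+1)$. For each successor $S$, put $V^*_S\equiv b\,\ell(S)$ if $S$ is a root, and $V_S^*=V_S$ if it is not. For windows $W$ and blocks $B$, define

$$a_W(\tau)=\inf\Big\{\|N\|+\sum_{S\in W}V_S^*(F_S)\ :\ N+\sum_{S\in W}F_S\succeq E_\tau(W)\Big\},\qquad a_B(\tau)=\sum_{W\subseteq B}a_W(\tau).\tag{8}$$

Then define

$$V_Q(F)=\inf\Big\{\|N\|+\sum_SV_S^*(F_S)+\sum_Ba_B(\tau_B)\ :\ N+\sum_SF_S+\sum_BE_{\tau_B}(B)\succeq F\Big\}.\tag{9}$$

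In (9), $S$ ranges only over the successors in large windows. The infima are over networks $N$, skeletons $F_S$ and types $\tau_B$. Finally, for a root $R$, let $U(R)$ be the infimum of $V_R(F)$ over one-vertex skeletons $F$.

We record two simple properties.

*Size.* By (3), the successors over a leaf $I$ and the terminals of $I$ lie in a set of diameter $C|I|$. Apply Repair to each leaf and concatenate. For any skeletons $F_S$ this gives
$$a_W(\tau)\le\sum_{S\in W}V_S^*(F_S)+Cr|W|.\tag{10}$$
Doing this along all of $t(Q)$ with $\tau=2$, and then repairing to $F$, gives $V_Q(F)\le\sum_S\sup V^*_S+Cr\ell(Q)$, where the sum is over all successors. The recursion reaches roots or unit cells within $D$ steps. Hence
$$V_Q(F)\le\Gamma\ell(Q),\qquad a_W(\tau)\le\Gamma|W|,\qquad\text{where }\Gamma=rC^D.\tag{11}$$

*Stability.* Moving one terminal in (8) or (9) by a distance $\delta$ changes the infimum by at most $2\delta$. To see this, add $\tau$ edges between its old and new positions.

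### 5.3 The recursion is accurate

**Lemma 8.** For every top $Q$ with $\ell=\ell(Q)\ge2$,
$$V_Q(\bar F_Q)\le\sum_{S\text{ successor}}V_S^*(\bar F_S)+(1+C\varepsilon)\nu(Q)+CrK\sigma(Q)+Cr^2\ell/A.$$

*Proof.* Let $N_Q$ be the sum of optimal trees for the hyperedges native to $Q$. Then $\|N_Q\|=\nu(Q)$ and $N_Q+\sum_S\bar F_S\succeq\bar F_Q$. If there are no necks, there is a single large window and we are done. Below, "port" means a port of a successor.

**Step 1: a map that pinches space at the necks.** Let $f(x)=x-\gamma(t(x))$. This map preserves $t$, and its inverse is $x\mapsto x+\gamma(t(x))$. Both are $(1+2\sqrt d\,\eta)$-Lipschitz.

Put $\eta'=7\sqrt d\,\eta<1$ and $\rho(p)=\eta'\operatorname{dist}(p,\text{necks})$. Write each point of $\mathbb R^d$ as $p\theta+q$ with $q\perp\theta$. Let $\pi$ keep $p$ and replace $q$ by its nearest point in the ball of radius $\rho(p)$ about 0. Projection onto a fixed ball is 1-Lipschitz, and $\rho$ is $\eta'$-Lipschitz. Since $|\theta|\ge1$, the map $\pi$ is $(1+\eta')$-Lipschitz. Thus $\Psi=f^{-1}\circ\pi\circ f$ is $(1+C\varepsilon)$-Lipschitz.

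Suppose a point $p\theta+q$ in the image of $\pi$ has $t$-coordinate equal to a neck $u$. Then $|p-u|=|q_j|\le\eta'|p-u|$, so $p=u$ and $q=0$. Therefore *the image of $\Psi$ meets the hyperplane $t=u$ only in $z(u)$.*

Next we bound how far ports move. Let $x$ be a port over a leaf $I$, and let $u$ be the neck nearest to $t(x)$. Put $\delta=|t(x)-u|$ and $e=x-z(t(x))$.

Since $f(x)=t(x)\theta+e$, its coordinates satisfy $|q|\le|e|$ and $|p-t(x)|\le|e|$. So $|\Psi x-x|\le2|e|$, and $\Psi x=x$ whenever $2|e|\le\eta'\delta$. Applying (3) at $t(x)$ and at $u$ gives
$$|e|\le48\sqrt d\,|I|\qquad\text{and}\qquad|e|\le\sqrt d\,(48s(u)+3\eta\delta).$$
It follows that $x$ moves only if $\delta<4Ks(u)$. In that case $|e|\le C\min(|I|,s(u))$.

**Step 2: routing through the necks.** The *strip* of a window $W$ is $\{x:t(x)\in W\}$. Strips are half-open, and we extend the first and last to infinity. To *route* an edge means to replace it by a polygonal path through the points $z(u)$, in order, for the necks $u$ that separate the strips of its ends.

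Replace each edge $xy$ of $N_Q$ by the routed edge from $\Psi x$ to $\Psi y$. The curve $\Psi([x,y])$ visits the required points $z(u)$ in order, so the new path has length at most $(1+C\varepsilon)|x-y|$.

Then join each port $x$ that is a vertex of $N_Q$ to $\Psi x$. Use one routed edge if its degree in $N_Q$ is odd, and two otherwise. This costs nothing if $x$ does not move, and at most $C|e|$ otherwise, because $z$ is $C$-Lipschitz. For a neck $u$, the leaves within distance $4Ks(u)$ of $u$ satisfy $\sum_I\min(|I|,s(u))\le CKs(u)$. Each has at most $Cr$ ports. So these links cost at most $CrK\sigma(Q)$ in total.

We obtain a network $N'$ with
$$\|N'\|\le(1+C\varepsilon)\nu(Q)+CrK\sigma(Q),\qquad G:=N'+\sum_S\bar F_S\succeq\bar F_Q .$$
Moreover $G=\sum_WG_W$, where $G_W$ contains $\bar F_S$ for all $S\in W$, and every vertex of $G_W$ lies in the strip of $W$ or is its right terminal. Two parts can share a vertex only if they are consecutive and the vertex is their common terminal.

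**Step 3: most windows carry only a parity.** Call a window an *anchor* if it is first or last, or if its strip contains a vertex of $\bar F_Q$. There are at most $r+2$ anchors. A *stretch* is a maximal sequence of consecutive windows that are not anchors.

Let $W$ belong to a stretch. Every component of $G_W$ contains a terminal of $W$, and $\partial G_W$ is either empty or the pair of terminals. The same alternative holds throughout the stretch, because shared terminals have even degree in $G$.

Call $W$ *intact* if $G_W$ connects its two terminals, and *broken* otherwise. The intact windows of a stretch satisfy $G_W\succeq E_\tau(W)$ for one common $\tau$.

No point of $X\cap Q$ lies over a window strictly between the first and last broken windows of a stretch. Otherwise some port there would be connected in $G$ to a vertex of $\bar F_Q$. The connecting path would have to cross one of those two broken windows from terminal to terminal.

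Call the anchors, and the first and last broken windows of each stretch, *special*. There are at most $Cr$ special windows. We claim that every small broken window lies within $2\ell/A^2$ of an end of a special window. If it is not itself special, it lies in one of the empty ranges just described. But the parent of its first leaf has length at most $2\ell/A^2$ and has a point of $X\cap Q$ over it. This proves the claim.

Call a block *damaged* if it contains an anchor or a broken window. The damaged blocks lie within distance $C\ell/A$ of at most $Cr$ points. So their total length is at most $Cr\ell/A$.

**Step 4: a feasible choice in (9).** In large windows, use the skeletons $\bar F_S$ and put the edges of $N'$ into $N$.

For an undamaged nondegenerate block $B$, replace $\sum_{W\subseteq B}G_W$ by $E_\tau(B)$, with the $\tau$ of its stretch. This preserves the relation $\succeq\bar F_Q$. By (8), $a_B(\tau)$ is at most the length of the edges of $N'$ in $B$ plus the values $V_S^*(\bar F_S)$ of its successors. A degenerate block adds only loops at an existing vertex.

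For a damaged block $B$, put all of $\sum_{W\subseteq B}G_W$ into $N$. The edges of its skeletons $\bar F_S$ cost at most $Cr|B|$. Take $\tau_B=2$ and bound $a_B(2)$ by (10).

It remains to attach $E_2(B)$ to the rest by a doubled edge. Some port lies over the parent of the first leaf of $B$. Either that port is still a vertex, or it lay in an undamaged block, whose nearer terminal is a vertex. In both cases there is a vertex within $C|B|$ of the terminals of $B$.

So each damaged block costs an additional $Cr|B|$, for a total of $Cr^2\ell/A$. ∎

**Proposition 9.** $\mathrm{OPT}\le\sum_{R\text{ root}}U(R)\le(1+C\varepsilon)\mathrm{OPT}$.

*Proof.* For the lower bound we prove the following by induction. For every top $Q$ and skeleton $F$, there are networks $G\succeq F$ that contain $X\cap Q$ and have length at most
$$V_Q(F)+\sum_{R\subsetneq Q\text{ root}}U(R),$$
up to an arbitrarily small slack. This holds for unit cells by definition.

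If $S$ is a root, take the network for a nearly optimal one-vertex skeleton and repair it to $F_S$, at cost at most $b\ell(S)$. Thus every successor $S$ has a network $G_S\succeq F_S$ containing $X\cap S$, of length at most $V_S^*(F_S)+\sum_{R\subseteq S}U(R)$ plus slack. Substitute these networks in (8) and (9), and use $\sum_{W\subseteq B}E_\tau(W)\succeq E_\tau(B)$ for nondegenerate blocks. This completes the induction.

For $Q_0$ and a one-vertex $F$, the resulting network is connected, contains $X$, and has $\partial G=\emptyset$. This proves the lower bound.

For the upper bound, Repair gives $V_R^*(\bar F_R)+U(R)\le V_R(\bar F_R)+2b\ell(R)$ for every root $R\ne Q_0$. Also $U(Q_0)\le V_{Q_0}(\bar F_{Q_0})$, and $V_Q(\bar F_Q)=0$ for unit tops. Summing Lemma 8 over all tops and cancelling gives
$$\sum_RU(R)\le(1+C\varepsilon)\|\mathcal E\|+2b\sum_{R\ne Q_0}\ell(R)+CrK\sum_Q\sigma(Q)+\frac{Cr^2}{A}\sum_Q\ell(Q).$$
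Now apply Lemma 4, (6), (7) and Lemma 7. ∎

## 6. Evaluating the recursion from few cells

### 6.1 Locality

For a cell $Q$, an axis $j$ and an integer $u$, the *view* $\mathcal V(Q,j,u)$ consists of the cells $S\subseteq Q$ whose projection to axis $j$ is within $\Lambda\ell(S)$ of $u$. Here $\Lambda=(A/\kappa)^3M^{CM^2}$. When $u$ lies in the projection of $Q$, the view includes all cells in $Q$ of side at least $\ell(Q)/\Lambda$.

**Lemma 10.** Let $Q$ be a top with $\ell=\ell(Q)\ge2$.

- (a) The statuses of the cells in $Q$ of side at least $\ell/\Lambda$ determine $\theta$, the large windows with their successors, and the nominal blocks. They determine the terminals of all blocks up to total error $C\ell/A$.
- (b) Let $u$ be an integer in a leaf $I$. Given $\theta$, the statuses of the cells of $\mathcal V(Q,j,u)$ of side at least $|I|/\Lambda$ determine the window $W$ containing $u$ and its successors. They determine its terminals up to error $C|W|/A$. Only $O_\varepsilon(H)$ nonempty cells need to be inspected.

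*Proof.* (b) To decide whether a child $I'$ of an internal interval is a leaf, we need only the cells of side $|I'|$ over intervals within $K|I'|$ of it. By Lemma 5, at most $CK$ of them are nonempty.

Descend towards $u$ to find $I$. Then walk through consecutive leaves in each direction. Stop at a marked boundary, at a length ratio greater than $M$, or after $2M^2$ steps. To detect a much shorter neighbor, it suffices to descend to $1/M$ times the length of the current leaf. This walk identifies $W$. It inspects $O_\varepsilon(H)$ intervals, all of length at least $|I|M^{-CM^2}$ and within distance $|I|M^{CM^2}$ of $u$.

For a terminal, let $J$ be the parent of the corresponding end leaf of $W$. By Lemma 6, only points within $K|J|$ of that end in the $t$-coordinate matter. Replace them by the corners of their cells of side $\max(1,|J|/A)$.

(a) The direction is determined by its definition. Every large window contains a leaf of length at least $\ell/(2M^2A^2)$, so the same walks find all large windows. Rounding all points to cells of side $\max(1,\ell/A^3)$ determines $z$ everywhere up to $C\ell/A^3$.

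Use the ends of the nominal blocks in place of the true ends. They differ at no more than $A$ cuts, by less than $\ell/A^2$ each. There are at most $CA^2$ blocks, so the total error is at most $C\ell/A$. ∎

The *seed* of a nonempty cell $P$ is the smallest heavy cell containing it. Its *path* consists of the cells between its seed and $P$, inclusive.

Put $\Lambda'=\Lambda^{D+2}$. The *neighborhood* of a cell $P$ consists of the cells within distance $\Lambda'\ell(P)$ of it whose sides lie in $[\ell(P)/\Lambda',\ell(P)]$. The *context* of $P$ is the union of the neighborhoods of the cells on its path.

**Lemma 11.** The statuses in the context of $P$ determine the tops on its path, with their directions and generations. Moreover, let $Q$ be the smallest top containing $P$, suppose $\ell(Q)\ge2$, and let $u\in t(P)$. If $S\in\mathcal V(Q,j,u)$ is nonempty and $\ell(S)\ge\ell(P)/(2\Lambda)$, then the context contains every cell in $S$ of side at least $\ell(S)/\Lambda^D$.

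*Proof.* The interval $t(P)$ is internal for $Q$. Put $\lambda=\max(\ell(S),\ell(P))$. By Lemma 5, $S$ lies within $C\Lambda\lambda$ of $P$. So the stated cells lie in the neighborhood of the cell of side $\lambda$ containing $P$, which is on the path. This proves the second claim.

For the first claim, descend from the seed, which is a top of generation 0. The neighborhood of a top determines its direction. At each step, the second claim supplies all the nonempty cells needed to decide whether the next cell lies over a leaf. ∎

### 6.2 Reduction to a sum over cells

We construct a function $\varphi$ on the nonempty cells such that
$$0\le\varphi(P)\le\Gamma'\ell(P),\qquad\sum_P\varphi(P)=(1\pm C\varepsilon)\mathrm{OPT},\qquad\text{where }\Gamma'=C\Lambda\Gamma .\tag{12}$$

**TSP.** Put $n_*=\Gamma^2A^6$. Choose independent uniform integers $u_{g,i}\in\{0,\dots,\ell_0-1\}$ for $0\le g<D$ and $1\le i\le n_*$. We define estimates $\hat V_Q$ recursively. Unit tops are evaluated exactly.

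Let $Q$ be a larger top, $g$ successor steps below the smallest root containing it. Let $u_i$ be the left end of $t(Q)$ plus $(u_{g,i}\bmod\ell(Q))$, and let $W_i$ be the window containing $u_i$.

Define $\hat a_W$ by (8), using the approximate terminals and the estimates $\hat V_S$ for non-root successors. Put
$$\hat a_B(\tau)=\frac1{n_*}\sum_{i:\,W_i\subseteq B}\frac{\ell(Q)}{|W_i|}\,\hat a_{W_i}(\tau).$$
Define $\hat V_Q$ by (9) in the same way, using $\hat a_B$. For a root $R$, define $\hat U(R)$ from $\hat V_R$ as before.

Let $\operatorname{err}(Q)=\sup_F|\hat V_Q(F)-V_Q(F)|$. There are three sources of error.

- *Sampling.* If the true values $a_{W_i}$ were used, $\hat a_B(\tau)$ would be unbiased, with standard deviation at most $\Gamma\ell(Q)/\sqrt{n_*}=\ell(Q)/A^3$ by (11). Over all blocks and both types, the expected absolute errors sum to at most $C\ell(Q)/A$.
- *Terminals.* Each window's expected weight in the sample is 1. By Lemma 10 and stability, the approximate terminals contribute at most $C\ell(Q)/A$ in expectation.
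- *Successors.* The errors of non-root successors depend only on the $u_{g',i}$ with $g'>g$, so they are independent of the $W_i$. Each enters with expected weight 1.

Hence
$$\mathbb E\operatorname{err}(Q)\le\sum_{S\text{ non-root successor}}\mathbb E\operatorname{err}(S)+C\ell(Q)/A.$$
By Lemma 7, it is likely that $\sum_R|\hat U(R)-U(R)|\le C\varepsilon\,\mathrm{OPT}$. Put $\varphi(R)=\min(\hat U(R),\Gamma\ell(R))$ on roots, and $\varphi=0$ elsewhere. Then (12) follows from (11) and Proposition 9.

**Steiner tree.** Here $a_W(1)=a_W(2)$, so $\sum_Ba_B$ is an additive constant in (9), and no nested sampling is needed. Let $V^\circ$, $a_W^\circ$ and $U^\circ$ be given by the same recursion with the term $\sum_Ba_B$ omitted from (9). Pulling these constants out of every infimum gives
$$\sum_RU(R)=\sum_RU^\circ(R)+\sum_{W\text{ small}}a^\circ_W,$$
where the last sum is over the small windows of all tops.

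Evaluate each term on the right with approximate terminals. Formula (9) for any one top occurs in exactly one term. So by Lemmas 7 and 10 the total error is at most $C\varepsilon\,\mathrm{OPT}$.

Assign the term $U^\circ(R)$ to $R$. Assign $a_W^\circ$ to the first nonempty cell $P$ over the parent of the first leaf of $W$. A cell receives at most two windows, each of length at most $\Lambda\ell(P)$. Let $\varphi(P)$ be the sum of its terms. Then (12) holds.

Each step of $V^\circ$ looks only at cells smaller by a factor of at most $\Lambda$, and there are at most $D$ steps. By Lemmas 10 and 11, the statuses in the context of $P$ determine $\varphi(P)$.

### 6.3 Sampling the sum

In one *trial*, give every cell $P$ a fresh value $\xi(P)$, uniform in $\{0,1/\ell_0,\dots,1-1/\ell_0\}$. The values are pairwise independent within a level and independent between levels.

A heavy cell *passes* if $\xi(P)<\ell(P)/\ell_0$. A light cell passes if $\xi(P)<1/2$. A nonempty cell is *selected* if every cell on its path passes. This has probability exactly $\ell(P)/\ell_0$. So
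$$Y=\sum_{P\text{ selected}}\varphi(P)\,\ell_0/\ell(P)$$
has mean $\sum_P\varphi(P)$.

Two cells with different seeds have disjoint paths, so they are selected independently. If $P,P'$ have the same seed and $R$ is the smallest cell containing both, then both are selected with probability $\ell(P)\ell(P')/(\ell_0\ell(R))$.

Let $m'(R)$ be the total side of the nonempty cells in $R$ that have the same seed as $R$. It is at most $\ell(R)+\sum m(R')$, where the sum is over the light quadtree children $R'$ of $R$. By (1) and (2),
$$\operatorname{Var}Y\le\Gamma'^2\ell_0\sum_R\frac{m'(R)^2}{\ell(R)}\le C\Gamma'^2\ell_0\Big(m(Q_0)+\sum_{R\text{ light}}\frac{m(R)^2}{\ell(R)}\Big)\le C\Gamma'^2\mu H^2\,\mathrm{OPT}^2.$$

Our output is the average of $T=\Gamma'^2\mu H^2/\varepsilon^2=O_\varepsilon(H^4)$ independent trials. By Chebyshev's inequality and (12), it is likely to be $(1\pm C\varepsilon)\mathrm{OPT}$.

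## 7. Proofs of the theorems

### Proof of Theorem 1

Run the algorithm below in parallel for each of the $O(\log\Delta)$ possible values of $\ell_0$. At the end, use an independent MST sketch to choose among them.

We construct a family of cells, *without looking at $X$*, whose nonempty members determine the output. Fix the shift. Call a random family *α-thin* if it contains each cell $S$ with probability at most $\alpha\ell(S)/\ell_0$. By (1), an α-thin family has at most $C\alpha H$ nonempty members in expectation.

1. Call $P$ a *candidate* if, in some trial, some cell $P'\supseteq P$ has $\xi(P')<\ell(P')/\ell_0$, and every cell $P''$ with $P\subseteq P''\subsetneq P'$ has $\xi(P'')<1/2$. The candidates are $TH$-thin. They include the paths of all selected cells, and their statuses determine which cells are selected.

2. Let $\mathcal A_0$ be the union of the neighborhoods of the candidates. This multiplies the thinness by at most $\Lambda'^{\,C}$. The family $\mathcal A_0$ contains the context of every selected cell.

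3. For TSP only, define $\mathcal A_{g+1}$ for $0\le g<D$ as a union of views. For every $Q\in\mathcal A_g$, every axis $j$ and every $i$, include the view of $Q$ at offset $u_{g,i}\bmod\ell(Q)$ along axis $j$. A given $S\subseteq Q$ lies in one such view with probability at most $C\Lambda\ell(S)/\ell(Q)$, independently of $\mathcal A_g$. At most $H$ cells contain $S$, so each round multiplies the thinness by at most $C\Lambda n_*H$. The families increase with $g$. By Lemma 10, the statuses in $\mathcal A_D$ determine $\hat U(R)$ for every selected root $R$.

4. For every cell $Q$ included so far, add all cells $R\subseteq Q$ with $h(R)<\ell(R)/\ell(Q)$. The earlier families do not depend on $h$, so this multiplies the thinness by at most $H$.

Call the result $\mathcal A$. Its nonempty members determine the status of every cell from steps 1–3, and hence the output.

It is likely that $\mathcal A$ has at most $s_*$ nonempty members. For Steiner tree we can take $s_*=O_\varepsilon(H^7)$. For TSP we have $D=\mathrm{poly}(1/\varepsilon)$, and $\Lambda'$, $\Gamma'$ and $n_*$ are at most $2^{\mathrm{poly}(1/\varepsilon)}$. So we can take $s_*=2^{\mathrm{poly}(1/\varepsilon)}H^{D+7}$.

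Consider the vector of point counts indexed by the cells of $\mathcal A$ that meet $[\Delta]^d$. Maintain its product with a Vandermonde matrix with $2s_*$ rows, modulo a sufficiently large prime of size $\mathrm{poly}(\Delta)$. Reed–Solomon decoding recovers the vector whenever it is $s_*$-sparse.

An update concerns only the $H$ cells containing the point. Membership in $\mathcal A$ is tested by enumerating the chains of ancestors and neighbors in steps 1–4. All random choices are integers or pairwise independent hash functions on domains of size $\mathrm{poly}(\Delta)$, so they fit in the stated space.

Finally, the infima can be evaluated in this space. In each component of a network $N$, keep a tree spanning its skeleton vertices, terminals and any required input point. For TSP, also keep edge-disjoint paths from the rest of $N$ that restore the parities. Straightening leaves at most twice as many vertices as were required. So each value $\varphi(P)$ is a minimization over $O_\varepsilon(1)$ points and discrete choices; for TSP their number is $2^{\mathrm{poly}(1/\varepsilon)}$. Exhaustive search on a sufficiently fine grid, with $O_\varepsilon(\log\Delta)$ bits per coordinate, evaluates it with negligible error.

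All ten likely events hold with probability at least 0.9. Rescaling ε completes the proof. ∎

### Proof of Theorem 2

Verify records until a valid one $x$ is found. Then verify in order of decreasing distance from $x$ to find the farthest valid record, at distance $\rho$. This costs at most two paid verifications. If there is no valid record or $\rho=0$, output 0.

Otherwise $\mathrm{OPT}\ge\rho$. Round the remaining records to a grid of spacing $\varepsilon\rho/n$. This changes OPT by at most $C\varepsilon\rho$ and gives $\Delta=O(n/\varepsilon)$. Treat coinciding records as one, verified by checking them until one is valid. Obtain $\ell_0$ from (MST).

To test whether a cell is nonempty, verify its records until one is valid. This costs 1 if the cell is nonempty and 0 otherwise. To find its status, count towards $Z(Q)$ and stop once $\mu$ is exceeded. So the status of an empty cell is free, and any other status costs $O_\varepsilon(H^2)$.

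In expectation there are $O_\varepsilon(H^6)$ nonempty candidates, and $O_\varepsilon(H^5)$ selected cells over all trials. Each context has $O_\varepsilon(H)$ cells. For TSP, evaluate $\hat U(R)$ adaptively. This visits $O_\varepsilon(1)$ tops and windows, and by Lemma 10 it inspects $O_\varepsilon(H)$ nonempty cells.

The expected total cost is therefore $O_\varepsilon(H^8)$. Abort if the cost exceeds 100 times this bound. ∎

### Proof of Corollary 3

We use the reduction from [CJKV22]. The optimal forest cost is the minimum, over partitions of the colors, of the sum of the Steiner tree lengths of the parts.

Keep $O(k)$ independent copies of the sketch from Theorem 1(b) for each color, sharing the randomness across colors. By linearity we obtain sketches of every union of colors. With probability at least 2/3, the medians of the copies are accurate for all $2^k$ unions. Minimize over the partitions. ∎

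## References

- [Aro98] S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. *J. ACM* 45, 1998.
- [Bak94] B. Baker. Approximation algorithms for NP-complete problems on planar graphs. *J. ACM* 41, 1994.
- [BD97] A. Borchers, D.-Z. Du. The k-Steiner ratio in graphs. *SIAM J. Comput.* 26, 1997.
- [BGK12] Y. Bartal, L.-A. Gottlieb, R. Krauthgamer. The traveling salesman problem: low-dimensionality implies a polynomial time approximation scheme. STOC 2012.
- [CJKV22] A. Czumaj, S. H.-C. Jiang, R. Krauthgamer, P. Veselý. Streaming algorithms for geometric Steiner forest. ICALP 2022. arXiv:2011.04324.
- [DS91] G. David, S. Semmes. Singular integrals and rectifiable sets in $\mathbb R^n$. *Astérisque* 193, 1991.
- [FIS08] G. Frahling, P. Indyk, C. Sohler. Sampling in dynamic data streams and applications. *Int. J. Comput. Geom. Appl.* 18, 2008.
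- [GTZ17] T. Gouleakis, C. Tzamos, M. Zampetakis. Faster sublinear algorithms using conditional sampling. SODA 2017. arXiv:1608.04759.
- [GTZ18] T. Gouleakis, C. Tzamos, M. Zampetakis. Certified computation from unreliable datasets. COLT 2018. arXiv:1709.03926.
- [Ind04] P. Indyk. Algorithms for dynamic geometric problems over data streams. STOC 2004.
- [Jon90] P. Jones. Rectifiable sets and the traveling salesman problem. *Invent. Math.* 102, 1990.
- [MT26] Metric TSP in sublinear time: breaking two approximation. arXiv:2611.04283, 2026.
- [Oki92] K. Okikiolu. Characterization of subsets of rectifiable curves in $\mathbb R^n$. *J. London Math. Soc.* 46, 1992.
- [Soh12] C. Sohler. TSP in the streaming model. *Open Problems in Sublinear Algorithms*, Problem 52, 2012.
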